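\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathsf D}
\newcommand{\J}{\mathsf J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Falconer's estimate is not universally sharp]{Falconer's estimate is not universally sharp: curved norms with threshold far below $d/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
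Let $B\subset\R^d$ be a symmetric convex body with smooth, positively curved boundary. Falconer's estimate $\mu\times\mu\{1\le\|x-y\|_B\le1+\epsilon\}\lesssim\epsilon$ holds when $\mu$ has finite $s$-energy for some $s>\frac{d+1}2$. Iosevich and Senger found a body for which this exponent is sharp, and asked whether it is sharp for every $B$.

We show that the answer is negative in all large dimensions. For each even $m\ge4$ we construct bodies, defined by forms of degree $m$, whose sharp exponent is $(1+o(1))\frac dm$ as $d\to\infty$. The same asymptotic is the threshold in the Falconer distance problem for these norms, both for positive measure and for intervals in pinned distance sets. The upper bound on the exponent also holds for arbitrarily small algebraic perturbations of the Euclidean ball.

In the other direction, we show that for every $B$, including the Euclidean ball, the sharp exponent is at least $\frac73$ when $d=4$ and at least $\frac83$ when $d=5$.
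\end{abstract}

\maketitle

\section{Introduction}

Falconer \cite{Fal} proved that a compact set in $\R^d$ of Hausdorff dimension greater than $\frac{d+1}2$ determines a set of distances of positive measure. The conjectured Euclidean threshold $\frac d2$ was recently reached by OpenAI \cite{OAI}; see also \cite{BIY}.

Falconer's argument is not tied to the Euclidean norm. Call $B\subset\R^d$ \emph{curved} if it is a symmetric convex body whose boundary is smooth and has nowhere vanishing Gaussian curvature. For such $B$, the estimate
\begin{equation}\label{key}
\mu\times\mu\{(x,y):1\le\|x-y\|_B\le1+\epsilon\}\lesssim\epsilon\qquad(0<\epsilon<1)
\end{equation}
holds whenever $\mu$ is compactly supported and
$$I_s(\mu)=\iint|x-y|^{-s}\,d\mu(x)\,d\mu(y)<\infty$$
for some $s>\frac{d+1}2$. Sets of dimension above $\frac{d+1}2$ determine an interval of $B$-distances (\cite{MS}, \cite{IMT}), and above $\frac{d+2}2$ they do so from a single point \cite{PP}.

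Let $s(B)$ be the infimum of those $s$ for which \eqref{key} holds for every compactly supported $\mu$ with $I_s(\mu)<\infty$. Thus $s(B)\le\frac{d+1}2$. Equality holds for every curved $B$ when $d=2$, by an example of Mattila \cite{Mat}, and when $d=3$, by its extension in \cite{IS}. The main theorem of Iosevich and Senger \cite{IS} gives equality in every dimension for one body, built from paraboloids. Analogues for triangles and dot products are in \cite{DeW} and \cite{IS2}. Problem 7.2 of \cite{IS} asks whether equality holds for all curved bodies when $d\ge4$. We show that in high dimensions it does not, and that $s(B)/d$ can be arbitrarily small.

\begin{theorem}\label{main}
Let $m\ge4$ be even and let $\alpha>\frac1m$. For every $d\ge d_0(m,\alpha)$ there is a form $P$ of degree $m$ on $\R^d$, with rational coefficients, such that
$$B=\{x:P(x)\le1\}\quad\text{and}\quad B_\eta=\{x:|x|^2+\eta P(x)\le1\}\quad(\eta>0)$$
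are curved bodies with the following properties.
\begin{enumerate}
\item[(i)] $\frac dm\le s(B)\le\alpha d$.
\item[(ii)] $s(B_\eta)\le\alpha d$ for every $\eta>0$.
\item[(iii)] Every compact $E\subset\R^d$ with $\dim_{\mathcal H}E>\alpha d$ has a point $y$ for which $\{\|x-y\|_B:x\in E\}$ contains an interval. For each $0<s<\frac dm$, there is a compact set of dimension $s$ whose set of $B$-distances has measure zero.
\end{enumerate}
\end{theorem}

\begin{remark}
As $\eta\to0$, the bodies $B_\eta$ converge smoothly to the Euclidean ball, whose exponent is at least $\frac d2$ by Falconer's lattice example. So that obstruction does not extend to all curved bodies. Burstein, Iosevich and Yavicoli \cite{BIY} observed, for the $\ell^d$ norm, that the lattice count gives a weaker obstruction in higher degree. Our contribution is an asymptotically matching upper bound, for suitable forms and all measures.
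\end{remark}

In low dimensions we find a new obstruction that applies to every body.

\begin{theorem}\label{low}
If $d\in\{4,5\}$, then $s(B)\ge\frac{d+3}3$ for every curved $B\subset\R^d$.
\end{theorem}

For the Euclidean ball, the best earlier lower bound known to us in these dimensions is $\frac d2$. By Theorem \ref{low}, the estimate \eqref{key} can fail there in a range where \cite{OAI} already gives positive measure.

\subsection{Structure of the paper}
The upper bounds in Theorem \ref{main} are proved in Section \ref{proof}. We estimate a bilinear oscillatory integral by H\"older's inequality and growth of sumsets. This scheme is that of Vinogradov's method and of Bourgain's extractor \cite{B05}; see \cite{Lew} and \cite{Li} for recent discrete results at arbitrarily small entropy rate. The difficulty here is that the decay must be integrable, so we need sumsets to grow after a number of additions that does not depend on $d$. Subsection \ref{norm} constructs the norm. Subsections \ref{entropy} and \ref{tree} prepare the tools, Subsection \ref{growthsec} proves the growth estimate, and Subsection \ref{assembly} converts it into decay. Section \ref{examples} contains the lower bounds in both theorems, and Section \ref{end} records what remains open.

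\section{Proof of the main result}\label{proof}

Write $m=2n$. We may assume that $\frac1{2n}<\alpha<\frac1n$. For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_2$ is the Hilbert--Schmidt norm, and $\le$ is the positive semidefinite order.

\subsection{Construction of the norm}\label{norm}
Let $p\ge n$ be a large integer, which will not depend on $d$. We split $x\in\R^{pd}$ into blocks $x_\beta\in\R^p$, $1\le\beta\le d$, and matrices into $p\times p$ blocks. For $1\le i\le n$ put
$$V_i=\bigoplus_{\beta=1}^d\operatorname{Sym}^i(\R^p),\qquad h_i=\dim V_i=d\binom{p+i-1}{i},$$
with the Euclidean norm on tensors. Note that
\begin{equation}\label{dims}
p\,h_i\le(i+1)h_{i+1}.
\end{equation}
The space $V_{i+1}$ is naturally a subspace of $\R^{pd}\otimes V_i$. Let $\Theta$ be the orthogonal projection onto it, and put $\Lambda_vz=\Theta(v\otimes z)$. Thus $\Lambda_v$ is blockwise symmetric multiplication by $v$, and
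$$\|\Lambda_v\|\le\max_\beta|v_\beta|,\qquad \Lambda_vA\Lambda_v^*=\Theta(vv^*\otimes A)\Theta^*.$$
On $V=V_1\oplus\dots\oplus V_n$ define
$$u(x)=\big((x_\beta^{\otimes i})_\beta\big)_{i=1}^n,\qquad (T_vz)_j=\sum_{l=1}^j\binom jl\Lambda_v^{j-l}z_l.$$
The binomial theorem gives $T_vT_{v'}=T_{v+v'}$ and $T_a u(x-a)=u(x)-u(a)$.

\begin{lemma}\label{code}
If $d$ is large in terms of $p$, there is a $d$-dimensional subspace $\cC\subset\R^{pd}$ with a rational orthonormal basis, and with orthogonal projection $\Pi$, such that:
\begin{enumerate}
\item[(a)] every nonzero vector of $\cC$ has fewer than $d$ zero coordinates;
\item[(b)] $\|\Pi_{\beta\beta}\|\le2/p$ for all $\beta$;
\item[(c)] if $0\le A,A'\le\Pi$ and $\kappa_A=d^{-1}\tr A$, then on $V_{i+1}$ $(1\le i<n)$ and on $V_2$ respectively,
$$\|\Theta(pA\otimes I)\Theta^*-\kappa_AI\|_2^2\le\frac{C_nh_{i+1}}p,\qquad
\|\Theta(pA\otimes pA')\Theta^*-\kappa_A\kappa_{A'}I\|_2^2\le\frac{C_nh_2}p.$$
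\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=pd$, and let $\cC$ be spanned by the first $d$ columns $o_j$ of a Haar random element of $SO(M)$. Then (a) holds almost surely. A function on $SO(M)$ that is $1$-Lipschitz for $\|\cdot\|_2$ deviates from its mean by more than $t$ with probability at most $2e^{-cMt^2}$ \cite[Chapter 5]{Mec}. Applied to the entries of $\Pi$, this gives (b), with strict inequality, with probability tending to $1$.

Let $\mathcal X$ be the compact set of symmetric matrices with entries in $[-p,p]$ and at most $2p^6$ nonzero entries in each row. Write $\Xi'=\Xi-M^{-1}(\tr\Xi)I$. We claim that, with probability tending to $1$,
\begin{equation}\label{sparse}
p\|\Pi\Xi'\Pi\|_2<2\|\Xi\|_2+\sqrt d\qquad\text{for all }\Xi\in\mathcal X.
\end{equation}
The mean of $\langle o_j,\Xi'o_l\rangle^2$ is $\frac{2\|\Xi'\|_2^2}{M(M+2)}$ if $j=l$, and at most $\frac{\|\Xi'\|_2^2}{M(M-1)}$ otherwise. So the left side of \eqref{sparse} has mean at most $\sqrt2\|\Xi\|_2$. It is $O_p(1)$-Lipschitz, so it exceeds its mean by $\sqrt d/2$ with probability at most $2e^{-c_pd^2}$. Only $e^{O_p(d\log d)}$ elements of $\mathcal X$ have entries in $M^{-1}\Z$, and they form an $O_p(d^{-1/2})$-net. The claim follows.

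The conditions obtained are open, and rational matrices are dense in $SO(M)$ by the Cayley transform. So we may take the $o_j$ rational.

To deduce (c), let $A^0=pA-\kappa_AI$. Let $\Omega$ consist of the pairs $(\beta,\beta')$ with $\beta=\beta'$ or $\|A^0_{\beta\beta'}\|_2>1/p$, and let $\Xi$ be the restriction of $A^0$ to these blocks. Since $\|A^0\|\le p$, we have $\Xi\in\mathcal X$. Since $\|A\|_2\le\sqrt d$,
$$\|\Xi\|_2^2=\tr(A^0\Xi)=p\tr(A\,\Pi\Xi'\Pi)\le2\sqrt d\,\|\Xi\|_2+d.$$
Hence $\|\Xi\|_2^2\le9d$. The operator $\Theta(A^0\otimes I)\Theta^*$ involves only the diagonal blocks of $A^0$, so its squared Hilbert--Schmidt norm is at most $9h_i$. By \eqref{dims}, this is the first bound.

The $(\beta,\beta')$ block of the second operator in (c) is a compression of
$$A^0_{\beta\beta'}\otimes pA'_{\beta\beta'}+1_{\beta=\beta'}\,\kappa_AI\otimes (A')^0_{\beta\beta}.$$
By (b) and positivity, $\|pA'_{\beta\beta'}\|_2^2\le4p$. The squared norms of the first terms therefore sum to at most $36pd$ over $\Omega$, and to at most $p^{-2}\|pA'\|_2^2\le d$ off $\Omega$. Those of the second terms sum to at most $9pd$. As $h_2\ge p^2d/2$, the second bound follows.
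\end{proof}

We identify $\R^d$ with $\cC$ through the rational basis, and define
$$P(x)=\sum_{\beta=1}^d|x_\beta|^m,\qquad x\in\cC.$$
By (a), any two nonzero $x,v\in\cC$ share a nonzero coordinate. Hence
$$P''(x)[v,v]\ge m\sum_\beta|x_\beta|^{m-2}|v_\beta|^2>0,$$
so $B$ and all the $B_\eta$ are curved. Our goal is the following estimate.

\begin{proposition}\label{decay}
There are $p$ and $c>0$, depending only on $m$ and $\alpha$, such that the following holds for all large $d$. Let $F(x)=a|x|^2+a'P(x)$ with $a\ge0$ and $a'>0$. If $\mu$ is compactly supported and $I_{\alpha d}(\mu)<\infty$, then
$$\int\Big|\int e^{i\lambda F(x-y)}\,d\mu(x)\Big|\,d\mu(y)\lesssim_{F,\mu}(1+|\lambda|)^{-cd}.$$
\end{proposition}

\subsection{Information-theoretic underpinnings}\label{entropy}
All random vectors other than Gaussians will take finitely many values. Let $Z$ take values in a Euclidean space of dimension $h$, and let $G$ be an independent standard Gaussian in that space. Put
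$$\D_r(Z)=r^{-2}\,\E\Cov(Z\mid Z+rG)=\E\Cov(G\mid Z+rG),\qquad \J_r(Z)=I-\D_r(Z).$$
The matrix $\D_r(Z)$ records the directions in which $Z$ is spread out at scale $r$. It is unchanged when $Z$ is translated. It satisfies $0\le\D_r(Z)\le I$, $\D_{cr}(cZ)=\D_r(Z)$ and $r^2\D_r(Z)\le\Cov Z$. The matrix $\J_r(Z)$ is the covariance of $\E[G\mid Z+rG]$.

Let $H_\rho(Z)$ be the mutual information between $Z$ and $Z+\rho G$. The identity of Guo, Shamai and Verd\'u \cite{GSV} and the Gaussian capacity bound \cite{CT} state that
\begin{equation}\label{immse}
H_\rho(Z)=\int_\rho^\infty\tr\D_r(Z)\,\frac{dr}r\le\frac h2\log\Big(1+\frac{\E|Z|^2}{h\rho^2}\Big).
\end{equation}
We write $\D_r(Z\mid Y)$ for the average of $\D_r$ over the conditional laws of $Z$ given $Y$, and $H(Y)$ for Shannon entropy.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] If $T$ is linear and $\|T\|\le1$, then $\D_r(TZ)\ge T\D_r(Z)T^*$. In particular, $\D_{cr}(Z)\ge c^{-2}\D_r(Z)$ for $c\ge1$.
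\item[(b)] $\D_r(Z\mid Y)\le\D_r(Z)$, and $\int_0^\infty\tr\big(\D_r(Z)-\D_r(Z\mid Y)\big)\frac{dr}r\le H(Y)$.
\item[(c)] If $|Z-Z'|\le\eta r$ always, where $\eta\le1$, then $\|\D_r(Z)-\D_r(Z')\|\lesssim\eta^{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extra information decreases the expected conditional covariance. This proves the first part of (b). It also proves (a), because the noisy observation of $TZ$ can be produced from $T(Z+rG)$ by adding independent Gaussian noise. By \eqref{immse} and the chain rule, the integral in (b) over $r\ge\rho$ is the mutual information between $Y$ and $Z+\rho G$, which is at most $H(Y)$.

For (c), let $\xi$ be a unit vector. Then
$$\langle\xi,\D_r(Z)\xi\rangle^{1/2}=\min_f\|\xi\cdot G-f(Z+rG)\|_{L^2}.$$
The minimizer has bounded $L^4$ norm, so truncating it at height $\eta^{-1/4}$ changes it by $O(\eta^{1/4})$ in $L^2$. We can couple the Gaussians so that $Z+rG=Z'+rG'$, and hence $|G-G'|\le\eta$, outside an event of probability at most $\eta$. Using the truncated minimizer for $Z'$ then costs a further $O(\eta^{1/4})$. The reverse inequality follows by symmetry.
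\end{proof}

The next lemma says that if doubling adds little entropy, then $\D_r$ is nearly a projection at most scales. It is a version, with a constant independent of the dimension, of the saturation phenomenon in Hochman's inverse theorem \cite{Hoc}. The proof combines the projection argument behind Stam's inequality with a Hermite expansion, as in Brown \cite{Bro}. Related uses of Gaussian smoothing appear in \cite{EM} and \cite{Kit}.

\begin{lemma}\label{sat}
If $Z'$ is an independent copy of $Z$, then
\begin{equation}\label{zeroone}
\int_\rho^\infty\tr\big(\D_r(Z)\J_r(Z)\big)\frac{dr}r\le4\big(H_\rho(Z+Z')-H_\rho(Z)\big).
\end{equation}
Consequently, if $\ell\ge1$ is an integer, $\rho\le2^{-\ell-1}$ and $|U|\le\rho^{-1}$, then some sum $\Sigma$ of at most $2^\ell$ independent copies of $U$ satisfies
\begin{equation}\label{saturate}
\int_\rho^\infty\tr\big(\D_r(U)\J_r(\Sigma)\big)\frac{dr}r\le\frac{12h}{\ell}\log\frac1\rho.
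\end{equation}
\end{lemma}

\begin{proof}
Fix $r$. Write $\J=\J_r(Z)$, $\phi(Z+rG)=\E[G\mid Z+rG]$ and $\bar\phi(g)=\E\phi(Z+rg)$. Put
$$\Delta_1=\tr\J-\tr\J_r(Z+Z'),\qquad\Delta_2=\tr\J-\tr\J_{\sqrt2r}(Z+Z').$$
Since $\E[\phi(Z+rG)G^*]=\J$, we have
\begin{equation}\label{split}
\tr(\J-\J^2)=\E|\phi(Z+rG)-\J G|^2=\E|\phi(Z+rG)-\bar\phi(G)|^2+\E|\bar\phi(G)-\J G|^2.
\end{equation}

Both $\phi(Z+rG)$ and $\phi(Z'+rG)$ have conditional expectation $\E[G\mid Z+Z'+rG]$ given $Z+Z'+rG$. Both are at squared $L^2$ distance $\Delta_1$ from it. The first term on the right of \eqref{split} is half their squared distance from each other, so it is at most $2\Delta_1$.

Let $G'$ be another independent Gaussian, and let $\bar G=(G+G')/\sqrt2$. The vector
$$\frac{\phi(Z+rG)+\phi(Z'+rG')}{\sqrt2}=\E[\bar G\mid Z+rG,\,Z'+rG']$$
has second moment $\tr\J$. It is therefore at squared distance $\Delta_2$ from $\E[\bar G\mid Z+Z'+\sqrt2r\bar G]$. Averaging over $Z$ and $Z'$, we see that $(\bar\phi(G)+\bar\phi(G'))/\sqrt2$ is within squared distance $\Delta_2$ of a function of $\bar G$. Expand $\bar\phi=\sum_{j\ge1}\phi_j$ by Hermite degree. Then $\phi_1(G)=\J G$ and $\E[\phi_j(G)\mid\bar G]=2^{-j/2}\phi_j(\bar G)$. Hence
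$$\sum_{j\ge2}(1-2^{1-j})\,\E|\phi_j(G)|^2\le\Delta_2,$$
and the last term in \eqref{split} is at most $2\Delta_2$. By \eqref{immse}, each $\Delta_i$ has integral at most $H_\rho(Z+Z')-H_\rho(Z)$. This proves \eqref{zeroone}.

Now let $\Sigma_j$ be a sum of $2^j$ independent copies of $U$. By \eqref{immse}, $H_\rho(\Sigma_\ell)\le3h\log(1/\rho)$. So some $j<\ell$ has $H_\rho(\Sigma_{j+1})-H_\rho(\Sigma_j)\le3h\ell^{-1}\log(1/\rho)$. Apply \eqref{zeroone} to $\Sigma=\Sigma_j$, and use $\D_r(U)\le\D_r(\Sigma)$, which follows from Lemma \ref{basic}(b).
\end{proof}

\subsection{Extracting a regular tree}\label{tree}
Let $\gamma>0$ be small, and fix an integer $b$ with $b^\gamma\ge400$. Put
$$\kappa=\frac1{8b^2},\qquad K=8\sqrt{\log 4p},\qquad\omega=\frac K{\sqrt d}.$$
Given a small $\delta>0$, define the integer $L$ by $\delta\le b^{-L}<b\delta$. Suppose that a Borel subset $E$ of the unit ball of $\cC$ carries a probability measure $\mu$ with
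\begin{equation}\label{frost}
\mu(B(x,r))\le\delta^{-\gamma d}r^{\alpha d}\qquad\text{for all $x$ and all $r>0$}.
\end{equation}
For a finite set $Q$, let $X_Q$ be a uniformly random point of $Q$.

\begin{lemma}\label{treelemma}
If $d$ is large, there are a finite set $E_0\subset E$, successively finer partitions $\cQ_0=\{E_0\},\cQ_1,\dots,\cQ_L$ of $E_0$, and a set $S\subset\{0,\dots,L-1\}$, such that:
\begin{enumerate}
\item[(a)] each $Q\in\cQ_t$ has diameter at most $b^{-t}$ and $\ell^\infty$-diameter at most $K(pd)^{-1/2}b^{-t}$;
\item[(b)] $\#(S\cap[0,t))\ge\alpha t-5\gamma L$ for $t=0,\dots,L$;
\item[(c)] if $t\in S$ and $Q\in\cQ_t$, then $A_Q=\D_{b^{-t}/\sqrt d}(X_Q)$ satisfies $0\le A_Q\le\Pi$ and $\tr A_Q\ge\kappa d$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first cover the unit ball of $\cC$ by at most $e^{2d}$ sets of $\ell^\infty$-diameter $K(pd)^{-1/2}$, using the dual Sudakov argument \cite[Section 3.3]{LT}. Let $g$ be a centered Gaussian with covariance $\Pi/d$, and let
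$$\Omega=\{x\in\cC:\|x\|_\infty\le\tfrac K4(pd)^{-1/2}\}.$$
By Lemma \ref{code}(b), each coordinate of $g$ violates this bound with probability at most $\frac1{2p}$. \v Sid\'ak's inequality \cite{Sid} says that the Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. So $\mathbb P(g\in\Omega)\ge e^{-d}$. By the symmetry of $\Omega$,
$$\mathbb P(g\in x+\Omega)\ge e^{-d|x|^2/2}\,\mathbb P(g\in\Omega)\ge e^{-2d}\qquad(x\in\cC,\ |x|\le1).$$
A maximal disjoint family of such translates thus has at most $e^{2d}$ members, and the corresponding sets $x+2\Omega$ give the cover.

For each $t$, take a maximal $b^{-t}/4$-separated net in $\cC$. Color it with $25^d$ colors so that points of one color are more than $3b^{-t}$ apart. Going from $t=L$ down to $t=0$, we build subsets of $E$ called clusters. The clusters of level $t$ will have diameters at most $b^{-t}$ and mutual distances at least $b^{-t}$.

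At level $L$, group the points of $E$ by nearest net point, keep the color of largest mass, and mark one point in each nonempty group. Given the clusters of level $t+1$, represent each by one of its marked points, and do the following.
\begin{itemize}
\item Group the clusters by the level $t$ net point nearest to their representatives, and keep the color of largest mass.
\item In each group, use the covering above to keep clusters whose representatives have $\ell^\infty$-diameter at most $K(pd)^{-1/2}b^{-t}/4$, retaining at least $e^{-2d}$ of the mass.
\item Each group has at most $b^d$ members, by volume comparison. Pigeonhole this number dyadically and discard the lightest members, so that all remaining groups have the same number $N_t$ of members. For large $d$ this retains at least $2^{-d}$ of the mass.
\end{itemize}
The unions of the groups are the clusters of level $t$. Each lies within $b^{-t}/2$ of its net point, which gives the diameter and separation bounds. There is only one cluster at level $0$.

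Let $E_0$ be the set of surviving marked points, partitioned by the surviving clusters. Since $\frac14+\frac2b\le1$, part (a) follows by induction. At least $400^{-d(L+1)}$ of the mass survives, so \eqref{frost} gives
$$N_0\cdots N_{t-1}\ge b^{d(\alpha t-2\gamma(L+1))}.$$
Hence (b) holds for $S=\{t:N_t\ge b^{\gamma d}\}$.

Let $t\in S$, $Q\in\cQ_t$ and $r=b^{-t}/\sqrt d$. By \eqref{immse}, applied in $\cC$, we have $H_r(X_Q)\le\frac d2\log2$. The cell of $\cQ_{t+1}$ containing $X_Q$ is uniform among at least $400^d$ cells. By Fano's inequality \cite{CT}, any guess of this cell from $X_Q+rG$ is wrong with probability at least $\frac12$. The cells are $b^{-t-1}$-separated, so any estimator of $X_Q$ has mean square error at least $b^{-2t-2}/8$. This is the trace bound in (c). Finally, $A_Q\le\Pi$ because $A_Q\le I$ and its range lies in $\cC$.
\end{proof}

In particular, if $t\in S$, $a\in Q\in\cQ_t$ and $w=b^t(X_Q-a)/\omega$, then
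\begin{equation}\label{w}
\|\Lambda_w\|\le1,\qquad\E\,ww^*\ge K^{-2}A_Q.
\end{equation}

\subsection{Growth of sumsets}\label{growthsec}
Let $\Gamma_k\subset V$ be the $k$-fold sumset of $u(E)-u(E)$. Let $|\Gamma_k|_\delta$ be the number of cubes of the $\delta$-grid that it meets.

\begin{proposition}\label{growth}
Let $\theta<n\alpha$. There is $\gamma>0$ such that for every large $p$ there is $k$, independent of $d$, with the following property. If $d$ is large, $\delta$ is small in terms of $d$, and $E$ satisfies \eqref{frost}, then $|\Gamma_k|_\delta\ge\delta^{-\theta h_n}$.
\end{proposition}

The idea is that $\Gamma_k$ nearly fills $V_i$ at most scales $b^{-(t_1+\dots+t_i)}$ with $t_1,\dots,t_i\in S$. Sums of branching scales are used in a similar spirit in Bourgain's proof of the discretized ring theorem \cite{B03}.

The parameters are chosen in the order $\gamma,b,p,k,d,R,\delta$, where $R$ is a large auxiliary integer. In this subsection $C$ depends only on $n$ and $b$, while $C_*$ may also depend on $p$. Constants in $O_d(\cdot)$ may depend on all parameters up to $d$. We write $o(1)$ for a number, vector or matrix that tends to zero as $R\to\infty$ with $d$ fixed, uniformly in everything else.

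Let $\cT_i(t)$ be the set of $\bt\in S^i$ with $t_i\ge t+R$ and $t_l\ge t_{l+1}+2R$ for $l<i$. Put
$$r_i(\bt,\sigma)=d^{-1/2}\,i!\,(2\omega)^{i-1}b^{\sigma-t_1-\dots-t_i},\qquad W_{i,t}z=\big(b^{(j-i)t}z_j\big)_{j=i}^n.$$
Write $V_{\ge i}=V_i\oplus\dots\oplus V_n$, and let $\tr_i$ be the trace of the $V_i$ diagonal block.

\begin{lemma}\label{induct}
For $2\le i\le n$ there are $k_i$, independent of $d$, and $\eta_i=CK^{2i}p^{-1/2}$, such that the following holds. For each $t$ and each $Q\in\cQ_t$ there are $a_Q\in Q$ and a random vector $Z_Q\in V_{\ge i}$ such that $T_{a_Q}Z_Q$ is always within $O_d(\delta)$ of $\Gamma_{k_i}$, and
\begin{equation}\label{Hi}
\sum_{\bt\in\cT_i(t)}\int_0^{n+1}\tr_i\J_{r_i(\bt,\sigma)}(W_{i,t}Z_Q)\,d\sigma\le\eta_ih_iL^i.
\end{equation}
\end{lemma}

\begin{proof}
Let $1\le i<n$. We prove the statement for $i+1$, assuming it for $i$ if $i\ge2$. Put $k_1=1$ and $\eta_1=0$. Fix $Q\in\cQ_t$ and write $W=W_{i+1,t}$. The elements of $\cT_{i+1}(t)$ are the pairs $(\bt,\tau)$ with $\tau\in S$, $\tau\ge t+R$ and $\bt\in\cT_i(\tau+R)$. Call $\tau$ admissible if it occurs in such a pair.

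\medskip
\noindent\emph{Step 1: spreading in most directions.} We find $a\in Q$ and, for each admissible $\tau$, a random vector $U_\tau\in V$ with $T_aU_\tau$ within $O_d(\delta)$ of $\Gamma_{k_i}$, having the following property. For all $(\bt,\tau)\in\cT_{i+1}(t)$, all $\sigma\in[0,n+1]$ and all matrices $0\le\mathsf E\le I$ on $V_{\ge i+1}$,
\begin{equation}\label{spread}
\tr_{i+1}\mathsf E\le C_*\tr\big(\mathsf E\,\D_r(WU_\tau)\big)+e(\bt,\tau,\sigma).
\end{equation}
Here $r=r_{i+1}((\bt,\tau),\sigma)=2(i+1)\omega b^{-\tau}r_i(\bt,\sigma)$, and the errors satisfy
\begin{equation}\label{errors}
\sum_{(\bt,\tau)}\int_0^{n+1}e(\bt,\tau,\sigma)\,d\sigma\le C(K^2\eta_i+p^{-1/2})h_{i+1}L^{i+1}.
\end{equation}

Given $a$, let $Q_\tau\in\cQ_\tau$ be the cell containing $a$. Let $X$ be uniform on $Q_\tau$, and let $Q'\in\cQ_{\tau+R}$ be the cell containing $X$. Let $a_{Q'}\in Q'$ be given by the induction hypothesis if $i\ge2$, and be any fixed point of $Q'$ if $i=1$. Put $v=a_{Q'}-a$ and $w=b^\tau v/\omega$. By \eqref{w},
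\begin{equation}\label{w2}
\|\Lambda_w\|\le1,\qquad\E\,ww^*\ge K^{-2}A_{Q_\tau}-o(1).
\end{equation}
Below, $\Lambda_w$ is the map $V_i\to V_{i+1}$, extended by zero on the other summands.

\emph{The case $i\ge2$.} Take any $a\in Q$ and put $U_\tau=T_vZ_{Q'}$, so that $T_aU_\tau=T_{a_{Q'}}Z_{Q'}$. Given $Q'$, we have $WU_\tau=\mathcal L\,W_{i,\tau+R}Z_{Q'}$ for a linear map $\mathcal L$. For $j\ge i+1$ and $i\le l\le j$, its $(j,l)$ block is
$$\binom jl b^{(j-i-1)t-(l-i)(\tau+R)}\Lambda_v^{j-l}=O_d\big(b^{-\tau}\,b^{-(j-i-1)(\tau-t)-(l-i)R}\big).$$
Since $\tau-t\ge R$, it follows that $\mathcal L=2(i+1)\omega b^{-\tau}\big(\tfrac12\Lambda_w+o(1)\big)$. Write $\J_{Q'}=\J_{r_i(\bt,\sigma)}(W_{i,\tau+R}Z_{Q'})$. By Lemma \ref{basic}(a),(b),
$$\D_r(WU_\tau)\ge\tfrac14\E\big[\Lambda_w(I-\J_{Q'})\Lambda_w^*\big]-o(1).$$
Now use \eqref{w2}, the first bound in Lemma \ref{code}(c), and Cauchy--Schwarz. This gives
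$$4\tr\big(\mathsf E\,\D_r(WU_\tau)\big)\ge\frac{\kappa\tr_{i+1}\mathsf E-Cp^{-1/2}h_{i+1}}{K^2p}-\E\tr_i\J_{Q'}-o(1).$$
So for large $R$, \eqref{spread} holds with $e=Cp^{-1/2}h_{i+1}+CK^2p\,\E\tr_i\J_{Q'}$. The induction hypothesis and \eqref{dims} give \eqref{errors}.

\emph{The case $i=1$.} Put $U_\tau=u(X-a)$, so that $T_aU_\tau\in\Gamma_1$. Here $\bt=t_1\ge\tau+2R$. Condition on the cell $Q''\in\cQ_{t_1}$ containing $X$. The derivative of $x\mapsto Wu(x-a)$ has components $jb^{(j-2)t}\Lambda_{x-a}^{j-1}$, $2\le j\le n$. On the convex hull of $Q''$ it therefore equals $2\omega b^{-\tau}(\Lambda_w+o(1))$. Thus $WU_\tau$ is within $o(1)\,r$ of a translate of $2\omega b^{-\tau}\Lambda_wX$. The three parts of Lemma \ref{basic} give
\begin{equation}\label{base}
\D_r(WU_\tau)\ge\tfrac14b^{-2n-2}\,\E\big[\Lambda_wA_{Q''}\Lambda_w^*\big]-o(1).
\end{equation}

We next decouple $A_{Q''}$ from $w$. Fix $t_1$. For $x\in Q$ and $t\le j\le t_1$, let $\bar A_j(x)$ be the average of $A_{Q''}$ over the level $t_1$ cells inside the level $j$ cell of $x$. When $x$ is uniform on $Q$, this is a martingale in $j$, and $\|\bar A_j\|_2^2\le d$. By orthogonality of its increments,
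$$\sum_\tau\E\|\bar A_{\tau+R}-\bar A_\tau\|_2^2\le Rd.$$
Put $\zeta(t_1,\tau)=\E\|\bar A_{\tau+R}(X)-\bar A_\tau(a)\|_2$, the mean being over $X\in Q_\tau$. Averaging over $a\in Q$ and using Cauchy--Schwarz, we can choose $a$ so that
$$\sum_{(t_1,\tau)\in\cT_2(t)}\zeta(t_1,\tau)\le L^2\sqrt{Rd/L}.$$

Since $w$ depends only on $Q'$, we may replace $A_{Q''}$ in \eqref{base} by $\bar A_{\tau+R}(X)$. We may then replace it by the fixed matrix $A'=\bar A_\tau(a)$, at a cost of at most $\zeta$ in norm. This matrix satisfies $0\le A'\le\Pi$ and $\tr A'\ge\kappa d$. By \eqref{w2},
$$\E[\Lambda_wA'\Lambda_w^*]\ge(Kp)^{-2}\,\Theta(pA_{Q_\tau}\otimes pA')\Theta^*-o(1).$$
The second bound in Lemma \ref{code}(c) now gives \eqref{spread}, with $e=Cp^{-1/2}h_2+O_d(\zeta)$. For small $\delta$, this implies \eqref{errors}.

\medskip
\noindent\emph{Step 2: saturation.} For $g\ge0$ and $c>0$, counting overlaps gives
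\begin{equation}\label{count}
\sum_{\bt\in\{0,\dots,L-1\}^j}\int_0^{n+1}g(cb^{\sigma-t_1-\dots-t_j})\,d\sigma\le CL^{j-1}\int_0^\infty g(r)\frac{dr}r.
\end{equation}
Set $U_\tau=0$ for inadmissible $\tau$. Let $U=U_\tau$, where $\tau$ is uniform in $\{0,\dots,L-1\}$. By Lemma \ref{basic}(b),
$$\sum_\tau\D_r(WU_\tau)\le L\,\D_r(WU).$$
Take $\rho=\delta^{n+1}$. For small $\delta$ we have $|WU|\le\rho^{-1}$, and all the radii in \eqref{spread} exceed $\rho$. By Lemma \ref{sat}, there is a sum $\Sigma$ of at most $2^\ell$ independent copies of $U$ such that \eqref{saturate} holds for $WU$ and $W\Sigma$.

Put $\mathsf E=\J_r(W\Sigma)$ in \eqref{spread}, sum over $(\bt,\tau)$ and integrate in $\sigma$. By \eqref{count}, applied for each $\tau$ with $j=i$, the first term on the right contributes at most $C_*\ell^{-1}L^{i+1}\dim V$. The ratio $\dim V/h_{i+1}$ depends only on $n$ and $p$. So we can fix $\ell$, independently of $d$, for which
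\begin{equation}\label{almost}
\sum_{(\bt,\tau)}\int_0^{n+1}\tr_{i+1}\J_r(W\Sigma)\,d\sigma\le C(K^2\eta_i+p^{-1/2})h_{i+1}L^{i+1}.
\end{equation}

\medskip
\noindent\emph{Step 3: removing the lower degrees.} Let $Y$ be the $\delta$-cube containing the projection of $\Sigma$ to $V_1\oplus\dots\oplus V_i$. Since $\Sigma=O_d(1)$, for small $\delta$ we have
$$H(Y)\le Ch_iL\le Ch_{i+1}L/p.$$
By Lemma \ref{basic}(b) and \eqref{count}, conditioning on $Y$ raises the left side of \eqref{almost} by at most $Ch_{i+1}L^{i+1}/p$ on average. Condition on a value of $Y$ for which \eqref{almost} still holds, with a larger $C$. Let $\Sigma_0$ be one value of the conditioned vector.

Let $Z_Q$ be the projection of $\Sigma-\Sigma_0$ to $V_{\ge i+1}$, and let $a_Q=a$. The discarded components are $O_d(\delta)$. So $T_aZ_Q$ is within $O_d(\delta)$ of $\Gamma_{k_{i+1}}$, where $k_{i+1}=2^{\ell+1}k_i$. Since $WZ_Q$ is a translate of the conditioned $W\Sigma$, the bound \eqref{Hi} holds for $i+1$.
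\end{proof}

We need two results from additive combinatorics.
\begin{itemize}
\item \emph{Green's removal lemma} \cite{Gre}. For $n\ge2$ and $\varepsilon>0$ there is $\varepsilon'>0$ with the following property. Suppose that subsets $A_0,\dots,A_n$ of an abelian group of order $N$ admit at most $\varepsilon'N^n$ solutions of $a_1+\dots+a_n=a_0$. Then all solutions can be destroyed by deleting at most $\varepsilon N$ elements from each set.
\item \emph{Mann's theorem} \cite{Man}, in its finite form, iterated. Let $0\in A\subset\Z_{\ge0}$ and $n\alpha'\le1$. If $\#(A\cap[1,t])\ge\alpha't$ for $t=1,\dots,N$, then the $n$-fold sumset satisfies $\#(nA\cap[1,N])\ge n\alpha'N$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{growth}]
Apply Lemma \ref{induct} with $i=n$ and $Q=E_0$. Since $T_a$ is the identity on $V_n$, we obtain $Z\in V_n$ within $O_d(\delta)$ of $\Gamma_k$, where $k=k_n$. Put
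$$c_0=d^{-1/2}n!(2\omega)^{n-1},\qquad\varphi(\tau)=\frac1{h_n}\int_0^{n+1}\tr\J_{c_0b^{\sigma-\tau}}(Z)\,d\sigma\le n+1.$$
All but $CRL^{n-1}$ elements of $S^n$ are rearrangements of elements of $\cT_n(0)$. So for small $\delta$,
$$\sum_{\bt\in S^n}\varphi(t_1+\dots+t_n)\le2\,n!\,\eta_nL^n.$$
Let $\mathcal B=\{\tau\in\{0,\dots,nL\}:\varphi(\tau)>\gamma\}$. At most $2\,n!\,\gamma^{-1}\eta_nL^n$ elements of $S^n$ have their sum in $\mathcal B$. Moreover $\eta_n\to0$ as $p\to\infty$, because $K$ grows only like $\sqrt{\log p}$. For large $p$, the removal lemma in $\Z/2nL\Z$ therefore gives $S'\subset S$ with
$$\#(S\setminus S')\le\gamma L,\qquad\#(nS'\cap\mathcal B)\le\gamma L.$$

Let $\alpha'=\alpha-\sqrt\gamma$, and let $t_0\in\{0,\dots,L\}$ minimize $\#(S'\cap[0,t))-\alpha't$. The minimum is at most $0$, so Lemma \ref{treelemma}(b) gives $t_0\le6\sqrt\gamma L$. By minimality,
$$\#(S'\cap[t_0,t_0+t))\ge\alpha't\qquad(t=1,\dots,L-t_0).$$
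In particular $t_0\in S'$. Mann's theorem applies, with $N=L-nt_0$, to
$$A=\{0\}\cup\{t-t_0+1:t\in S',\ t\ge t_0\}.$$
Let $S^*=nS'\cap[0,L]$. Since $A+t_0\subset S'+\{0,1\}$, we get
$$\#(S^*+\{0,\dots,n\})\ge n\alpha'(L-nt_0).$$
The left side is the length of $\bigcup_{\tau\in S^*}[\tau-n-1,\tau]$. Also $\sum_{\tau\in S^*}\varphi(\tau)\le(n+3)\gamma L$. Restrict the integral in \eqref{immse} to the radii $c_0b^{-y}$ with $y$ in this union. We obtain
$$H_{c_0b^{-L}}(Z)\ge(n\alpha-C_n\sqrt\gamma)\,h_nL\log b,$$
where $C_n$ depends only on $n$.

On the other hand, condition on the $\delta$-cube containing $Z$. Lemma \ref{basic}(b) and \eqref{immse} give
$$H_{c_0b^{-L}}(Z)\le\log|\Gamma_k|_\delta+O_d(1).$$
The proposition follows if $\gamma$ was chosen with $n\alpha-C_n\sqrt\gamma>\theta$.
\end{proof}

\subsection{Using growth to obtain the needed decay}\label{assembly}
Fix $\frac12<\theta'<\theta<n\alpha$. Take $\gamma,p,k$ from Proposition \ref{growth}. By \eqref{dims}, we may take $p$ so large that
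\begin{equation}\label{hprime}
h':=h_n+2(h_1+\dots+h_{n-1})\le(\tfrac12+\theta')h_n.
\end{equation}
The next lemma is the usual flattening argument, as in \cite{BG}.

\begin{lemma}\label{flat}
There is an integer $q$, independent of $d$, such that the following holds for large $d$ and small $\delta$. Let $\mu$ be a measure of mass at most $1$ on the unit ball of $\cC$, with $\mu(B(x,r))\le\delta^{-\gamma d/2}r^{\alpha d}$ for all $x,r$. Let $\pi$ be its image in $\Z^{\dim V}$ under $x\mapsto\lfloor u(x)/\delta\rfloor$, in orthonormal coordinates. Then $\|\pi^{*q}\|_{\ell^2}^2\le\delta^{\theta'h_n}$.
\end{lemma}

\begin{proof}
Suppose that this fails for $q=2^\ell$, and put $N=\delta^{-h_n/\ell}$. Then some $f=\pi^{*2^j}$ with $j<\ell$ satisfies
$$\|f*f\|_{\ell^2}\ge N^{-1}\|f\|_{\ell^2},\qquad y:=\|f\|_{\ell^2}^2>\delta^{\theta'h_n}.$$
Let $A=\{y/(100N^2)\le f\le10Ny\}$. The part of $f$ above this range has $\ell^1$ norm at most $1/(10N)$. The part below it has $\ell^2$ norm at most $\sqrt y/(10N)$. By Young's inequality,
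$$\|(f1_A)*(f1_A)\|_{\ell^2}\ge\frac{\sqrt y}{2N}.$$
So $A$ has additive energy $\gtrsim N^{-6}y^{-3}$, and $N^{-2}\lesssim y\,\#A\lesssim N^2$. The Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequality \cite{TV} give $A'\subset A$ with
$$f(A')\ge N^{-C},\qquad\#(kA'-kA')\le N^{Ck}\delta^{-\theta'h_n},$$
where $C$ is absolute.

Since $f$ is the convolution of $\pi$ with a measure of mass at most $1$, some translate of $A'$ has $\pi$-measure at least $N^{-C}$. Let $E$ be its preimage in the unit ball. Choose $\ell$ so large that
$$\frac{Ch_n}{\ell}\le\frac{\gamma d}2,\qquad\frac{Ck}\ell<\theta-\theta'.$$
This choice does not depend on $d$, because $h_n/d$ does not. The normalized restriction of $\mu$ to $E$ then satisfies \eqref{frost}, while $|\Gamma_k|_\delta\lesssim_d\#(kA'-kA')$. For small $\delta$ this contradicts Proposition \ref{growth}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
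The class of phases $F$ is invariant under dilation, so we may assume that $\mu$ is a probability measure on the unit ball. Let $\lambda$ be large and positive, and put $\delta=1/\lambda$. Let $\mu_1$ be the restriction of $\mu$ to the set of $x$ where
$$\int|x-y|^{-\alpha d}\,d\mu(y)\le2^{-\alpha d}\delta^{-\gamma d/2}.$$
Then $\mu_1$ satisfies the hypothesis of Lemma \ref{flat}, and $\mu-\mu_1$ has mass $\lesssim\lambda^{-\gamma d/2}$. It suffices to bound
$$\mathcal I=\int\Big|\int e^{i\lambda F(x-y)}\,d\mu_1(x)\Big|\,d\mu_1(y).$$

For $1\le j\le n$, the part of $P(x-y)$ of degree $j$ in $x$ is linear in $u(x)_j$. The same holds with $x$ and $y$ exchanged. Let $g$ be a standard Gaussian in $\R^p$. Since $|z|^{2n}$ is a constant multiple of $\E(g\cdot z)^{2n}$, the part of bidegree $(n,n)$ is a nonzero multiple of
$$\sum_\beta\E(g\cdot x_\beta)^n(g\cdot y_\beta)^n.$$
This is a positive definite bilinear form on $V_n$, evaluated at $u(x)_n$ and $u(y)_n$. We include $-2a\,x\cdot y$ in the part of degree one in $x$. Altogether,
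$$F(x-y)=F(x)+F(y)+\Phi(x)\cdot\Psi(y),$$
where $\Phi,\Psi:\cC\to\R^{h'}$ are polynomial maps and $u$ is a linear function of each of them.

Two applications of H\"older's inequality give
$$\mathcal I^{q^2}\le\Big|\iint\exp\Big(i\lambda\sum_{j=1}^q\Phi(x^j)\cdot\sum_{l=1}^q\Psi(y^l)\Big)f_1(\mathbf x)f_2(\mathbf y)\,d\mu_1^q(\mathbf x)\,d\mu_1^q(\mathbf y)\Big|,$$
with $|f_1|,|f_2|\le1$. The double large sieve \cite[Lemma 2.4]{BI} states that complex measures $\nu_1,\nu_2$ on a fixed bounded subset of $\R^{h'}$ satisfy
$$\Big|\iint e^{i\lambda\xi\cdot\xi'}d\nu_1(\xi)\,d\nu_2(\xi')\Big|^2\lesssim\lambda^{h'}\prod_{j=1}^2|\nu_j|\times|\nu_j|\{|\xi-\xi'|\le\lambda^{-1}\}.$$
Apply it to the images of $f_1\mu_1^q$ and $f_2\mu_1^q$ under the two sums. Since $u$ is a linear function of both $\Phi$ and $\Psi$, each factor in the product is $\lesssim\|\pi^{*q}\|_{\ell^2}^2$. By Lemma \ref{flat} and \eqref{hprime},
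$$\mathcal I^{2q^2}\lesssim\lambda^{h'-2\theta'h_n}\le\lambda^{-(\theta'-\frac12)d}.$$
As $q$ does not depend on $d$, the proposition follows.
\end{proof}

We can now prove the upper bounds in Theorem \ref{main}. Take $d$ so large that $cd>1$, and let $\mu$ be compactly supported with $I_{\alpha d}(\mu)<\infty$. By Proposition \ref{decay}, the image of $\mu\times\mu$ under $F(x-y)$ has an integrable Fourier transform, and hence a bounded density. If the norm with unit ball $\{F\le1\}$ takes a value in $[1,1+\epsilon]$ at $x-y$, then
$$1\le F(x-y)\le(1+\epsilon)^m.$$
This proves \eqref{key} for $B$ and for every $B_\eta$.

If $\dim_{\mathcal H}E>\alpha d$, Frostman's lemma provides such a probability measure $\mu$ on $E$. By Fubini's theorem, for $\mu$-almost every $y$ the image of $\mu$ under $x\mapsto P(x-y)=\|x-y\|_B^m$ has an integrable Fourier transform. It therefore has a continuous density, and its support contains an interval. This proves the first assertion of (iii).

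\section{The constructions of Falconer and Mattila revisited}\label{examples}

We first show that examples at separate scales can be combined into a single measure.

\begin{lemma}\label{glue}
Let $0<s<d$. Suppose that along a sequence $\epsilon\to0$ there are probability measures $\mu_\epsilon,\nu_\epsilon$ in a fixed ball, and numbers $t_\epsilon\approx1$, such that
$$\frac{\mu_\epsilon\times\nu_\epsilon\{(x,y):|\|x-y\|_B-t_\epsilon|\le C\epsilon\}}{\epsilon\sqrt{I_s(\mu_\epsilon)I_s(\nu_\epsilon)}}\longrightarrow\infty.$$
Then \eqref{key} fails for some compactly supported $\mu$ with $I_s(\mu)<\infty$. In particular $s(B)\ge s$.
\end{lemma}

\begin{proof}
After dilation by $(t_\epsilon-C\epsilon)^{-1}$, the distances in question lie in $[1,1+C'\epsilon]$. Choose $\epsilon_j\to0$ for which the ratio exceeds $8^j$, and put
$$\mu=\sum_j2^{-j}\big(I_s(\mu_{\epsilon_j})^{-1/2}\mu_{\epsilon_j}+I_s(\nu_{\epsilon_j})^{-1/2}\nu_{\epsilon_j}\big).$$
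The energies are bounded below, so $\mu$ is finite. Since $I_s^{1/2}$ satisfies the triangle inequality, $I_s(\mu)<\infty$. At thickness $C'\epsilon_j$, the left side of \eqref{key} is at least $2^j\epsilon_j$.
\end{proof}

\subsection{The lattice example}
We follow Falconer \cite{Fal}. Let $0<s<\frac dm$ and $\epsilon=N^{-d/s}$. Let $E_N$ be the closed $\epsilon$-neighborhood of $N^{-1}\{0,\dots,N\}^d$. Normalized Lebesgue measure on $E_N$ has $s$-energy $\lesssim1+N^{-d}\epsilon^{-s}\lesssim1$.

Since $P$ is a rational form of degree $m$, the lattice points determine $O(N^m)$ distinct $B$-distances. Some distance $t_\epsilon\approx1$ is therefore taken by a proportion $\gtrsim N^{-m}$ of the pairs. As $N^m\epsilon\to0$, Lemma \ref{glue} gives $s(B)\ge\frac dm$.

The $B$-distance set of $E_N$ has measure $O(N^m\epsilon)$. For a rapidly increasing sequence $N_j$, the set $\bigcap_jE_{N_j}$ has dimension $s$ by \cite{Fal}, and its $B$-distance set has measure zero. This completes the proof of Theorem \ref{main}.

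\subsection{A Mattila-type example}
Mattila's example rests on two parallel plates of width $\sqrt\epsilon$ and thickness $\epsilon$. To prove Theorem \ref{low}, we make one plate smaller, which allows the other to spread along $\partial B$.

Let $d\in\{4,5\}$ and $2<s<\frac{d+3}3$. Let $\nu_\epsilon$ be the uniform probability measure on $[0,\sqrt\epsilon]^2\times[0,\epsilon]^{d-2}$. Let $\mu_\epsilon$ be normalized surface measure on the part of $\partial B$ where the first two coordinates of the unit normal are at most $\sqrt\epsilon$ in absolute value. By Taylor's theorem, $\|x-y\|_B=1+O(\epsilon)$ for all $x\in\operatorname{supp}\mu_\epsilon$ and $y\in\operatorname{supp}\nu_\epsilon$.

The Gauss map of $\partial B$ is a diffeomorphism, so
$$\mu_\epsilon(B(x,r))\lesssim\min(r^{d-3},\,r^{d-1}/\epsilon).$$
Directly from the definition,
$$\nu_\epsilon(B(x,r))\lesssim\min(r^2/\epsilon,\,r^d/\epsilon^{d-1}).$$
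Since $\max(2,d-3)<s<d-1$, these bounds give $I_s(\mu_\epsilon)\lesssim\epsilon^{(d-3-s)/2}$ and $I_s(\nu_\epsilon)\lesssim\epsilon^{1-s}$. The ratio in Lemma \ref{glue} is thus $\gtrsim\epsilon^{(3s-d-3)/4}$, which tends to infinity. This proves Theorem \ref{low}.

\section{Concluding remarks}\label{end}

Among curved bodies in $\R^d$, the largest value of $s(B)$ is $\frac{d+1}2$ by \cite{IS}, while the infimum is $o(d)$ by Theorem \ref{main}. Our proof uses the removal lemma and gives a very large $d_0$. So the question of \cite{IS} remains open for finitely many $d$, starting with $d=4$.

\begin{problem}
Is there a curved $B\subset\R^4$ with $s(B)<\frac52$? How does $\inf_Bs(B)$ grow with $d$?
\end{problem}

We have not determined the exponent of the Euclidean ball. Our argument needs the terms of degree at least four, and its constants depend on $\eta$.

\begin{problem}
Find $s(B)$ for the Euclidean ball when $d\ge4$. It lies in $[\frac73,\frac52]$ for $d=4$, in $[\frac83,3]$ for $d=5$, and in $[\frac d2,\frac{d+1}2]$ for $d\ge6$.
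\end{problem}

\end{document}
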